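\documentclass[a4paper,UKenglish]{lipics-v2021}
\usepackage{mathtools}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\INT}{INT}
\DeclareMathOperator{\COV}{COV}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\ACz}{\mathsf{AC}^0}

\newtheorem{question}[theorem]{Question}
\newenvironment{proofofclaim}[1][Proof of claim]{\begin{claimproof}[#1]}{\end{claimproof}}
\nolinenumbers
\hideLIPIcs

\title{Minimal Blocks, Sparse Rectangles, and Boolean Matrix Multiplication in Constant Depth}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Boolean Matrix Multiplication in Constant Depth}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}

\maketitle

\begin{abstract}
We show that computing the Boolean product of two $n\times n$ matrices requires $n^{2.04}$ wires in $\ACz$ circuits of any constant depth. The bound persists up to depth $\delta\log n/\log\log n$ for a constant $\delta>0$, and it also holds for deciding whether an $n$-vertex graph has diameter at most two. In particular, the exponent of Boolean matrix multiplication in constant depth does not tend to two as the depth grows.
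We also prove a lower bound of $n^{2+c}$, with $c=c(\gamma)>0$, for the product of an $n\times n^\gamma$ matrix and an $n^\gamma\times n$ matrix, for every $\gamma\in(0,1]$. For small $\gamma$, Coppersmith's algorithm computes this product with $n^{2+o(1)}$ operations. Small-depth circuits are therefore polynomially less efficient than fast matrix multiplication, and we show that the depth needed to match it is $\Theta(\log n/\log\log n)$.
\end{abstract}

\section{Introduction}
The \emph{Boolean product} of two $0/1$ matrices $A$ and $B$ has the entries $(AB)_{a,b}=\bigvee_k (A_{a,k}\wedge B_{k,b})$. Computing it is a basic step in algorithms for reachability, parsing, and subgraph detection.
The definition gives a circuit of depth two and size $O(n^3)$ for $n\times n$ matrices.
All known polynomial improvements pass through algebraic matrix multiplication, beginning with Strassen~\cite{strassen}, and a recent preprint brings the exponent down to $9/4$~\cite{openai}. If the inner dimension is a small power of $n$, then Coppersmith~\cite{coppersmith} even reaches the optimal exponent $2$.
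Without algebra, the savings are subpolynomial. The breakthrough of Abboud, Fischer, Kelley, Lovett, and Meka~\cite{afklm} has recently been sharpened to time $n^3/2^{\Omega(\sqrt{\log n})}$~\cite{clw}.
\par
It is a long-standing problem to prove that algebraic cancellation is needed for these speed-ups. Lower bounds with an exponent above $2$ are known in several restricted models.
Monotone circuits need cubic size~\cite{pratt,paterson,mehlhorn}. Lingas~\cite{lingas} obtained nearly cubic bounds in the presence of negations, provided that the conjunctions are binary and are nested to a depth that is only a small multiple of $\log n$.
Das, Koucký, and Saks~\cite{dks} proved a bound of $n^{7/3-o(1)}$ for algorithms that split rows, then take unions of the pieces, and then concatenate the results. They left open the problem of finding more general models in which quadratic algorithms can be ruled out.
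\par
The standard model that has unrestricted negation and fan-in, but provably cannot count, is the class $\ACz$ of constant-depth circuits with AND, OR, and NOT gates. None of the results above covers it. This leaves the constant-depth version of the question of whether matrix multiplication has exponent two.
\begin{question}
\label{q}
    Is there, for every $\varepsilon>0$, a constant $d$ such that the Boolean product of two $n\times n$ matrices has circuits of depth $d$ with $O(n^{2+\varepsilon})$ wires?
\end{question}
The difficulty is that the exponent of the lower bound must not decay with the depth.
For comparison, consider the product over the two-element field in circuits with arbitrary gates. Depth two requires a cubic number of wires~\cite{jukna}, but the bounds of Raz and Shpilka~\cite{razshpilka} for larger depths exceed $n^2$ only by slowly growing factors.
\par
Another line of research does give depth-independent exponents for $\ACz$. It starts with Rossman's $n^{k/4}$ bound for the $k$-clique problem~\cite{rossman08}, and it has recently produced bounds of $n^{k-\varepsilon}$ for $k$-Orthogonal Vectors~\cite{clss,chukhin}. However, for triangles and for pairs of vectors, which are the cases that reduce to a single $n\times n$ product, these bounds stay below $n^2$.
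We are not aware of an earlier bound of the form $n^{2+c}$, with $c>0$ independent of the depth, for Boolean matrix multiplication.
\par
The main contributions of this paper are two results on the Boolean product in small depth. Throughout, the \emph{size} of a circuit is its number of wires.
First, we answer Question~\ref{q} in the negative.
\begin{theorem}
\label{thm:square}
    There is a constant $\delta>0$ such that, for all sufficiently large $n$, every circuit of depth at most $\delta\log n/\log\log n$ that computes the Boolean product of two $n\times n$ matrices has size at least $n^{2.04}$.
\end{theorem}
The hardness does not depend on having many outputs. We obtain the same bound for deciding whether a graph has diameter at most two (Corollary~\ref{cor:graphs}).
\par
Second, we separate small-depth circuits from fast matrix multiplication and locate the depth at which the separation ends. By the \emph{$\gamma$-rectangular product} we mean the Boolean product of an $n\times\lfloor n^\gamma\rfloor$ matrix and an $\lfloor n^\gamma\rfloor\times n$ matrix.
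\begin{theorem}
\label{thm:rect}
    Let $0<\gamma\leq 1$.
    \begin{enumerate}[(i)]
        \item There are constants $c=\Omega(\gamma/\log(2/\gamma))$ and $\delta>0$ such that, for all sufficiently large $n$, every circuit of depth at most $\delta\log n/\log\log n$ for the $\gamma$-rectangular product has size at least $n^{2+c}$.
        \item If $\gamma\leq 1/6$, then for every $\varepsilon>0$ the $\gamma$-rectangular product has circuits of size $O(n^{2+\varepsilon})$ and depth $O(\log n/\log\log n)$.
    \end{enumerate}
\end{theorem}
Part (ii) is a routine implementation of Coppersmith's algorithm. Its purpose is to show that the depth in part (i) is optimal up to a constant factor.
\par
The lower bounds have two ingredients. In Section~\ref{sec:intersection} we place a set on every vertex of a bipartite graph and ask whether the two sets on every edge intersect. We show that if the graph has no small dense subgraph, then a shallow circuit must spend polynomially many wires on each edge.
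The argument follows Rossman~\cite{rossman08} in applying the switching lemma to every gate and examining the first gate at which two parts of a witness meet. The random sets are those used by Babai, Frankl, and Simon~\cite{bfs} for set disjointness. What is different here is that we count how many edges one gate can serve, and that we work at a typical \emph{accepted} input, where each edge has logarithmically many witnesses.
\par
In Section~\ref{sec:decomposition} we pack these hard instances into one matrix product. For this we split an almost quadratic set of matrix positions into induced subgraphs without small dense parts. This is a relative of the decompositions into induced matchings of Ruzsa and Szemerédi~\cite{rs} and of Alon, Moitra, and Sudakov~\cite{ams}, the latter of whom also work with agreements between words. Such decompositions were used for Boolean matrix multiplication in~\cite{dks}. We need polynomially fewer than $n$ pieces, so our pieces cannot be matchings.
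Section~\ref{sec:main} combines the two ingredients, and Section~\ref{sec:applications} contains the applications.

\section{Preliminaries}
\subsection{Circuits and Random Restrictions}
We write $[n]=\{1,\ldots,n\}$, and $\log$ denotes the logarithm to base $2$.
A \emph{circuit} consists of AND and OR gates of unbounded fan-in, whose inputs are other gates, variables, negated variables, or constants. Its \emph{depth} is the largest number of gates on a directed path. Allowing NOT gates anywhere changes the size by at most a constant factor, by De Morgan's laws. No uniformity is assumed.
\par
For $S\geq 2$ and $d\geq 1$, a Boolean function is \emph{$(S,d)$-computable} if it has a circuit of size at most $S$ and depth at most $d$. This property is preserved when variables are fixed to constants. A \emph{restriction} $\rho$ gives each variable a value in $\{0,1,*\}$, and $f|_\rho$ is the resulting function of the variables with value $*$. We write $\DT(f)$ for the least depth of a decision tree for $f$.
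\par
We use the following form of Håstad's switching lemma. It is Rossman's formulation~\cite{rossman19} of the multi-switching lemma~\cite{hastad}, and it also follows from the main theorem of~\cite{hms} by unfolding the circuit into a formula of size at most $S^d$.
\begin{theorem}[\cite{hastad,rossman19,hms}]
\label{thm:switching}
    There is an absolute constant $C_0\geq 1$ with the following property. Let $f$ be $(S,d)$-computable and put $\lambda=(C_0\log S)^d$. Let $\rho$ independently give each variable the value $*$ with probability $\alpha$, and otherwise a uniformly random bit. Then $\Pr[\DT(f|_\rho)\geq h]\leq(\lambda\alpha)^h$ for every positive integer $h$.
\end{theorem}
From now on, $\lambda$ always denotes $(C_0\log S)^d$. Our restrictions are biased towards $0$, and for these only the ratio between stars and ones matters.
\begin{lemma}
\label{lemma:biased}
    Let $f$ be $(S,d)$-computable, and let $r_*\geq 0$ and $r_1>0$ satisfy $2r_1+r_*\leq 1$. Let $\rho$ independently give each variable the value $*$ with probability $r_*$, the value $1$ with probability $r_1$, and the value $0$ otherwise. Then $\Pr[\DT(f|_\rho)\geq h]\leq(\lambda r_*/r_1)^h$ for every positive integer $h$.
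\end{lemma}
\begin{proof}
    Sample $\rho$ in two stages. First keep each variable with probability $2r_1+r_*$ and set the others to $0$. The resulting function is still $(S,d)$-computable. Then apply the restriction of Theorem~\ref{thm:switching} to the kept variables, with $\alpha=r_*/(2r_1+r_*)\leq r_*/r_1$.
\end{proof}

\subsection{Minimal Blocks}
\begin{definition}
    Let $f$ be a Boolean function and let $z$ be an input. A set $D$ of variables that are $0$ in $z$ is a \emph{minimal block} of $f$ at $z$ if setting all variables of $D$ to $1$ changes the value of $f$, and no proper subset of $D$ has this property.
\end{definition}
Minimal blocks are nonempty, and a nonconstant function has at least one minimal block at the all-zero input.
\begin{lemma}
\label{lemma:tree}
    If $\DT(f)=k$, then $f$ depends on fewer than $2^k$ variables. At the all-zero input, $f$ has at most $2^k$ minimal blocks, and each has at most $k$ elements.
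\end{lemma}
\begin{proof}
    A decision tree of depth $k$ has fewer than $2^k$ internal nodes and at most $2^k$ leaves. Let $D$ be a minimal block, and follow the path of the input whose ones are exactly $D$. Let $D'\subseteq D$ be the set of queried variables that have value $1$. The input whose ones are exactly $D'$ follows the same path, so $D'=D$ by minimality. Thus $\abs{D}\leq k$, and the leaf determines $D$.
\end{proof}

Let $\mu_p$ be the distribution in which each variable is independently $1$ with probability $p$. For a positive integer $h$, define
\[
    M_h(f,z)\coloneqq\sum_{D} p^{\abs{D}},
\]
where $D$ ranges over the minimal blocks of $f$ at $z$ with $\abs{D}\leq h$. The next lemma is a higher-order version of the familiar bound on the average sensitivity of small circuits~\cite{boppana}.
\begin{lemma}
\label{lemma:mass}
    If $f$ is $(S,d)$-computable and $0<p\leq 1/3$, then $\E_{z\sim\mu_p}[M_h(f,z)^2]\leq 2(8\lambda)^{2h}$.
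\end{lemma}
\begin{proof}
    Sample $z\sim\mu_p$ and independently turn each of its zeros into a star with probability $r=p/(8\lambda)$. Call the resulting restriction $\rho$. Lemma~\ref{lemma:biased} applies with $r_1=p$ and $r_*=(1-p)r$, and it gives $\Pr[\DT(f|_\rho)\geq k]\leq 8^{-k}$ for all $k\geq0$.

    Let $N$ be the number of minimal blocks of $f$ at $z$ that consist entirely of stars. These are minimal blocks of $f|_\rho$ at the all-zero input, so $N\leq 2^{\DT(f|_\rho)}$ by Lemma~\ref{lemma:tree}. Hence $\E[N^2]\leq\sum_{k\geq 0}4^k8^{-k}=2$.
    On the other hand, a block $D$ consists of stars with probability $r^{\abs{D}}$, so $\E[N\mid z]\geq(8\lambda)^{-h}M_h(f,z)$. The result follows from Jensen's inequality.
\end{proof}

\section{Intersections Along a Sparse Graph Must Be Paid For Edge by Edge}
\label{sec:intersection}
Let $L=(U,V,E)$ be a bipartite graph. For $P\subseteq U$ and $Q\subseteq V$, let $e(P,Q)$ be the number of edges between $P$ and $Q$.
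\begin{definition}
    Let $\kappa$ and $s$ be positive integers. The graph $L$ is \emph{$(\kappa,s)$-sparse} if $e(P,Q)\leq\kappa(\abs{P}+\abs{Q})$ whenever $\abs{P}\leq s$ and $\abs{Q}\leq s$.
\end{definition}
A disjoint union of $(\kappa,s)$-sparse graphs is $(\kappa,s)$-sparse. Moreover, splitting arbitrary sets $P$ and $Q$ into parts of size at most $s$ shows that a $(\kappa,s)$-sparse graph satisfies
\begin{equation}
\label{eq:sparse}
    e(P,Q)\leq\kappa\Bigl(\abs{P}\Bigl\lceil\frac{\abs{Q}}{s}\Bigr\rceil+\abs{Q}\Bigl\lceil\frac{\abs{P}}{s}\Bigr\rceil\Bigr)
    \leq\kappa\Bigl(\abs{P}+\abs{Q}+\frac{2\abs{P}\abs{Q}}{s}\Bigr).
\end{equation}
For a positive integer $t$, we consider the following function of the variables $x_{u,i}$ and $y_{v,i}$, where $u\in U$, $v\in V$, and $i\in[t]$:
\[
    \INT_{L,t}\coloneqq\bigwedge_{uv\in E}\ \bigvee_{i\in[t]}(x_{u,i}\wedge y_{v,i}).
\]
The goal of this section is to show that when $t$ is slightly larger than $s^2$, this function needs roughly $s$ wires per edge.
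\begin{theorem}
\label{thm:int}
    Let $L=(U,V,E)$ be $(\kappa,s)$-sparse, with $E\neq\varnothing$ and $s\geq 3$, and let $t\geq s^2\ln(4\abs{E})$. Suppose that $\INT_{L,t}$ is $(S,d)$-computable, and let $h$ be a positive integer such that $16S\abs{E}(2\lambda/s)^h\leq 1$. Then
    \[
        S\geq\frac{s\abs{E}}{40\kappa\,(8\lambda)^{2h}\,(4+4t/s^2)^{2^h}}.
    \]
\end{theorem}
\begin{proof}
    Put $p=1/s$ and $\mu=\mu_p$. Take a circuit of size at most $S$ and depth at most $d$ for $\INT_{L,t}$. Remove gates of fan-in less than two, and replace each remaining gate by a chain of binary gates of the same type. This gives at most $S$ binary gates. Each of them computes the AND or the OR of some of the inputs of an original gate, so its function is $(S,d)$-computable.
    Let $\Pi$ be the set of ordered pairs $(f,g)$ of functions that are, in either order, the two inputs of a binary gate. Then $\abs{\Pi}\leq 2S$, and all functions occurring in $\Pi$ are $(S,d)$-computable.

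    For an input $z$ and an edge $uv$, let
    \[
        W\coloneqq\{i\in[t]\mid x_{u,i}=y_{v,i}=1\text{ in }z\}
    \]
    be the set of witnesses of $uv$. The \emph{cube} of $(z,uv)$ is the restriction that frees the variables $x_{u,i}$ and $y_{v,i}$ for $i\in W$ and fixes all other variables as in $z$.
    For a function $f$, let $f^{x}_{z,uv}$ be obtained by restricting $f$ to this cube and then setting the free $y$-variables to $0$. Define $f^{y}_{z,uv}$ symmetrically, by setting the free $x$-variables to $0$.
    Call $z$ \emph{good} if $\INT_{L,t}(z)=1$ and, for all $uv\in E$ and $(f,g)\in\Pi$,
    \[
        \DT(f^x_{z,uv})<h\qquad\text{and}\qquad\DT(g^y_{z,uv})<h.
    \]

    \begin{claim}
    \label{claim:good}
        An input $z\sim\mu$ is good with probability at least $1/2$.
    \end{claim}
    \begin{proofofclaim}
        The probability that some edge has no witness is at most $\abs{E}(1-p^2)^t\leq 1/4$.

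        Now fix $uv$ and $(f,g)$. Condition on the set $Y=\{i\mid x_{u,i}=0,\ y_{v,i}=1\}$ and on all variables that belong to vertices other than $u$ and $v$. The pairs $(x_{u,i},y_{v,i})$ with $i\notin Y$ remain independent. They take the values $(0,0)$, $(1,0)$, and $(1,1)$ with probabilities proportional to $(1-p)^2$, $p(1-p)$, and $p^2$.
        In $f^x_{z,uv}$, the variable $y_{v,i}$ is set to $0$ in all three cases, while $x_{u,i}$ receives the value $0$, $1$, and $*$, respectively.

        Thus, under the conditioning, $f^x_{z,uv}$ is a random restriction of one fixed $(S,d)$-computable function of the variables $x_{u,i}$ with $i\notin Y$. The value $0$ is at least as likely as the value $1$, which is the hypothesis $2r_1+r_*\leq1$ of Lemma~\ref{lemma:biased}. Also, $r_*/r_1=p/(1-p)\leq 2p$. Therefore $\Pr[\DT(f^x_{z,uv})\geq h]\leq(2\lambda p)^h$.
        The same bound holds for $g^y_{z,uv}$. The total probability of these events over all edges and all pairs is at most $4S\abs{E}(2\lambda p)^h\leq 1/4$.
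    \end{proofofclaim}

    For $u\in U$, let $\B_u(f,z)$ be the family of sets $I\subseteq[t]$ with $\abs{I}\leq h$ such that $\{x_{u,i}\mid i\in I\}$ is a minimal block of $f$ at $z$. For $v\in V$, define $\B_v(g,z)$ in the same way using the variables $y_{v,i}$.

    \begin{claim}
    \label{claim:meet}
        Let $z$ be good and let $uv\in E$. There are a pair $(f,g)\in\Pi$ and a set $J$ of at most $2^h$ witnesses of $uv$ with the following property. If $z'$ is obtained from $z$ by setting $x_{u,i}$ and $y_{v,i}$ to $0$ for all $i\in J$, then $J$ contains a member of $\B_u(f,z')$ and a member of $\B_v(g,z')$.
    \end{claim}
    \begin{proofofclaim}
        Restrict the whole circuit to the cube of $(z,uv)$. The output is $1$ when all free variables are $1$. It becomes $0$ if we set all free $x$-variables to $0$, and also if we instead set all free $y$-variables to $0$. Hence the restricted output depends on variables of both kinds.

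        Take the first binary gate, in a topological order, whose restricted function depends on variables of both kinds. Each of its two inputs depends on at most one kind. It follows that one input $f$ restricts to a nonconstant function of the $x$-variables alone, and the other input $g$ restricts to a nonconstant function of the $y$-variables alone. These restrictions are $f^x_{z,uv}$ and $g^y_{z,uv}$, so both have decision trees of depth less than $h$.

        Let $J$ be the set of witnesses $i$ such that $f^x_{z,uv}$ depends on $x_{u,i}$ or $g^y_{z,uv}$ depends on $y_{v,i}$. Lemma~\ref{lemma:tree} gives $\abs{J}\leq 2^h$.
        The input $z'$ lies in the cube. If we start at $z'$ and vary only the variables $x_{u,i}$ with $i\in J$, then $f$ still computes the nonconstant function $f^x_{z,uv}$, because $J$ contains the indices of all variables on which this function depends. All of the varied variables are $0$ in $z'$. By Lemma~\ref{lemma:tree}, they include a minimal block of $f$ at $z'$ with fewer than $h$ elements. The argument for $g$ is symmetric.
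    \end{proofofclaim}

    We now move the count from $z$ to $z'$. Define
    \[
        \Phi(f,g,z')\coloneqq\sum_{uv\in E}\ \sum_{I\in\B_u(f,z')}\ \sum_{I'\in\B_v(g,z')}p^{2\abs{I\cup I'}}.
    \]
    For each good $z$ and each edge $uv$, Claim~\ref{claim:meet} provides a tuple $(z',uv,f,g,I,I',J)$ with $I\in\B_u(f,z')$, $I'\in\B_v(g,z')$, and $I\cup I'\subseteq J$. This tuple determines $z$, and
    \[
        \mu(z)=\Bigl(\frac{p}{1-p}\Bigr)^{2\abs{J}}\mu(z')\leq 4^{2^h}p^{2\abs{J}}\mu(z').
    \]
    For fixed $I$ and $I'$, the sum of $p^{2\abs{J}}$ over all $J$ with $I\cup I'\subseteq J\subseteq[t]$ and $\abs{J}\leq 2^h$ is at most
    \[
        p^{2\abs{I\cup I'}}\sum_{j=0}^{2^h}(tp^2)^j\leq p^{2\abs{I\cup I'}}(1+tp^2)^{2^h}.
    \]
    Summing $\mu(z)$ over all good $z$ and all edges, and using Claim~\ref{claim:good}, we obtain
    \begin{equation}
    \label{eq:count}
        \frac{\abs{E}}{2}\leq(4+4tp^2)^{2^h}\sum_{(f,g)\in\Pi}\ \E_{z'\sim\mu}[\Phi(f,g,z')].
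    \end{equation}
    It remains to show that each pair contributes little. This is the only place where sparsity is used.

    \begin{claim}
    \label{claim:phi}
        For each $(f,g)\in\Pi$ we have $\E_{z'\sim\mu}[\Phi(f,g,z')]\leq 10\kappa p(8\lambda)^{2h}$.
    \end{claim}
    \begin{proofofclaim}
        Fix $z'$, and write $M=M_h(f,z')$ and $M'=M_h(g,z')$.
        If $I\neq I'$, then $2\abs{I\cup I'}\geq\abs{I}+\abs{I'}+1$. The terms of $\Phi$ with $I\neq I'$ therefore sum to at most $pMM'$.

        For a nonempty set $I$, put $P_I=\{u\mid I\in\B_u(f,z')\}$ and $Q_I=\{v\mid I\in\B_v(g,z')\}$. Then $\sum_I p^{\abs{I}}\abs{P_I}\leq M$ and $\sum_I p^{\abs{I}}\abs{Q_I}\leq M'$. By~\eqref{eq:sparse}, the terms with $I=I'$ sum to
        \[
            \sum_{I\neq\varnothing}p^{2\abs{I}}e(P_I,Q_I)
            \leq\kappa\sum_{I\neq\varnothing}p^{2\abs{I}}\bigl(\abs{P_I}+\abs{Q_I}+2p\abs{P_I}\abs{Q_I}\bigr)
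            \leq\kappa p(M+M'+2MM').
        \]
        Hence $\Phi(f,g,z')\leq\kappa p(M+M'+3MM')$. By Lemma~\ref{lemma:mass} and the Cauchy--Schwarz inequality, each of $M$, $M'$, and $MM'$ has expectation at most $2(8\lambda)^{2h}$.
    \end{proofofclaim}

    Substituting Claim~\ref{claim:phi} and $\abs{\Pi}\leq 2S$ into~\eqref{eq:count} proves the theorem.
\end{proof}

\section{A Dense Graph Can Be Split into Few Sparse Induced Subgraphs}
\label{sec:decomposition}
Theorem~\ref{thm:int} alone does not give a superquadratic bound, since a sparse graph has few edges. In this section we fit many sparse graphs into the positions of one matrix, so that they fill nearly all positions up to a logarithmic factor and do not interfere with each other.
\begin{definition}
    A \emph{$(K,\kappa,s)$-decomposition} of a set $R\subseteq[n]\times[n]$ is a family of rectangles $P_\beta\times Q_\beta\subseteq[n]\times[n]$, for $\beta\in[K]$, such that
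    \begin{enumerate}[(i)]
        \item every element of $R$ lies in exactly one rectangle, and
        \item for each $\beta$, the bipartite graph with sides $P_\beta$ and $Q_\beta$ and edge set $R\cap(P_\beta\times Q_\beta)$ is $(\kappa,s)$-sparse.
    \end{enumerate}
\end{definition}
The rectangles are allowed to overlap outside $R$. In the construction, every row and every column receives a random word, and a position belongs to $R$ if its two words agree in exactly the expected number of coordinates. A rectangle prescribes that many symbols of both words. A position of the rectangle then belongs to $R$ only if the two words disagree everywhere else, which makes the induced graph sparse.
\begin{lemma}
\label{lemma:decomposition}
    Let $q\geq 2$ and $\kappa$ be positive integers, and let $\sigma$ and $\nu$ be positive reals, such that
    \begin{equation}
    \label{eq:params}
        \nu\geq 1+\ln q,\qquad\kappa\geq 6\nu,\qquad\kappa\Bigl(1-\sigma-\frac{\kappa+1}{q}\Bigr)\geq 2\nu+1.
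    \end{equation}
    For all sufficiently large $n$, with $w=\lceil(\ln n)/\nu\rceil$ and $s=\lfloor\eu^{\sigma w}\rfloor$, there is a set $R\subseteq[n]\times[n]$ with $\abs{R}\geq n^2/(2qw+2)$ that has a $(K,\kappa,s)$-decomposition with $K\leq(\eu q^2)^w$.
\end{lemma}
\begin{proof}
    Put $m=qw$, and note that $n\leq\eu^{\nu w}$. Give each of the $n$ rows and each of the $n$ columns an independent uniformly random word in $[q]^m$. Let $R$ consist of the pairs $(a,b)$ such that the words of row $a$ and column $b$ agree in exactly $w$ coordinates.

    For each set $J\subseteq[m]$ of size $w$ and each $\tau\in[q]^J$, take the rectangle formed by the rows and the columns whose words restrict to $\tau$ on $J$. The number of rectangles is $\binom{m}{w}q^w\leq(\eu q^2)^w$. A pair in $R$ lies in exactly one of them, namely the one given by its set of agreements and the common symbols there. This proves condition (i).

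    The number of agreements of a fixed pair is binomially distributed, with $m+1$ possible values and mode $w$. Thus each pair lies in $R$ with probability at least $1/(m+1)$. These events are pairwise independent, since conditioning on one of the two words does not change the probability. By Chebyshev's inequality, $\abs{R}\geq n^2/(2m+2)$ with probability $1-o(1)$.

    We turn to condition (ii). For a set $X$ of $\kappa$ rows, or of $\kappa$ columns, let $d_i(X)$ be the number of distinct symbols that their words have in coordinate $i$. Say that $X$ is \emph{spread} if
    \[
        \Xi(X)\coloneqq\sum_{i=1}^m(\kappa-d_i(X))\leq\kappa^2w.
    \]

    \begin{claim}
    \label{claim:spread}
        With probability $1-o(1)$, all sets of $\kappa$ rows and all sets of $\kappa$ columns are spread.
    \end{claim}
    \begin{proofofclaim}
        Reveal the words of $X$ one symbol at a time. The quantity $\Xi(X)$ counts the symbols that repeat an earlier symbol in the same coordinate. A symbol of the $j$th word does so with conditional probability at most $(j-1)/q$. Hence
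        \[
            \E[2^{\Xi(X)}]\leq\prod_{j=1}^{\kappa}\Bigl(1+\frac{j-1}{q}\Bigr)^m\leq\eu^{\kappa^2w/2}.
        \]
        By Markov's inequality, $X$ fails to be spread with probability at most $\eu^{-(\ln 2-1/2)\kappa^2w}\leq\eu^{-0.19\kappa^2w}$. There are at most $2n^\kappa\leq 2\eu^{\kappa\nu w}\leq 2\eu^{\kappa^2w/6}$ sets $X$, and $1/6<0.19$.
    \end{proofofclaim}

    For $J\subseteq[m]$ of size $w$, let $G_J$ be the bipartite graph that joins a row to a column if their words disagree in every coordinate outside $J$. The graph induced by $R$ on a rectangle $(J,\tau)$ is a subgraph of $G_J$. It therefore suffices to prove the following.

    \begin{claim}
    \label{claim:sparse}
        With probability $1-o(1)$, all graphs $G_J$ are $(\kappa,s)$-sparse.
    \end{claim}
    \begin{proofofclaim}
        Suppose that $e(P,Q)>\kappa(\abs{P}+\abs{Q})$ in $G_J$, where $\abs{P},\abs{Q}\leq s$. Deleting a vertex that has at most $\kappa$ neighbours on the other side preserves this inequality. We may thus assume that $P$ and $Q$ are nonempty and that every vertex of either set has at least $\kappa$ neighbours in the other. By symmetry, it is enough to bound the probability of such a configuration with $j\coloneqq\abs{Q}\geq\abs{P}$. Note that $j\geq\kappa$.

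        Fix the words of the rows. By Claim~\ref{claim:spread}, we may assume that all sets of $\kappa$ rows are spread. For such a set $X$ we have $\sum_{i\notin J}d_i(X)\geq\kappa(m-w)-\kappa^2w$. The probability that a given column is adjacent in $G_J$ to all of $X$ is therefore
        \[
            \prod_{i\notin J}\Bigl(1-\frac{d_i(X)}{q}\Bigr)\leq\exp\Bigl(-\kappa w\Bigl(1-\frac{\kappa+1}{q}\Bigr)\Bigr)\eqqcolon\pi.
        \]
        The words of different columns are independent. There are at most $(\eu q)^w$ choices for $J$, at most $n^j$ choices for each of $P$ and $Q$, and at most $s^\kappa$ choices of $\kappa$ neighbours in $P$ for each column of $Q$. The last inequality in~\eqref{eq:params} gives $n^2s^\kappa\pi\leq\eu^{-w}$. So the probability that a configuration exists is at most
        \[
            (\eu q)^w\sum_{j\geq\kappa}(n^2s^\kappa\pi)^j\leq 2(\eu q)^w\eu^{-\kappa w}.
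        \]
        This tends to zero because $\kappa\geq 6\nu>1+\ln q$.
    \end{proofofclaim}

    For large $n$, some choice of words thus satisfies both the bound on $\abs{R}$ and condition (ii).
\end{proof}

\section{Boolean Matrix Multiplication Is Superquadratic in Small Depth}
\label{sec:main}
We first prove the lower bound for a function with a single output. For $R\subseteq[n]\times[n]$, an $n\times\lfloor n^\gamma\rfloor$ matrix $A$, and an $\lfloor n^\gamma\rfloor\times n$ matrix $B$, define
\[
    \COV_{R,\gamma}(A,B)\coloneqq\bigwedge_{(a,b)\in R}(AB)_{a,b}.
\]
\begin{proposition}
\label{prop:cover}
    Let $0<\gamma\leq 1$. Suppose that $q,\kappa,\sigma,\nu$ are as in Lemma~\ref{lemma:decomposition} and that
    \begin{equation}
    \label{eq:fit}
        \gamma\nu>1+2\ln q+2\sigma.
    \end{equation}
    For every $c$ with $0<c<\sigma/\nu$ there is $\delta>0$ such that, for all sufficiently large $n$, there is a set $R\subseteq[n]\times[n]$ for which $\COV_{R,\gamma}$ has no circuit of size at most $n^{2+c}$ and depth at most $\delta\log n/\log\log n$.
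\end{proposition}
\begin{proof}
    Put $\theta=\sigma/\nu$, which is less than $1$. Take $R$, $s$, and the rectangles $P_\beta\times Q_\beta$ from Lemma~\ref{lemma:decomposition}. Then $\abs{R}=n^{2-o(1)}$ and $s\geq n^\theta/2$. Let $t=\lceil s^2\ln(4n^2)\rceil$. By~\eqref{eq:fit},
    \[
        Kt=O\bigl(n^{(1+2\ln q+2\sigma)/\nu}\log n\bigr)=o(n^\gamma).
    \]
    Let $L$ be the disjoint union of the graphs induced by $R$ on the rectangles. Its vertices are the pairs $(\beta,a)$ with $a\in P_\beta$ on one side and the pairs $(\beta,b)$ with $b\in Q_\beta$ on the other. The graph $L$ is $(\kappa,s)$-sparse and has exactly $\abs{R}$ edges.

    Index $Kt$ of the columns of $A$, and the corresponding rows of $B$, by $[K]\times[t]$. Substitute
    \[
        A_{a,(\beta,i)}=x_{(\beta,a),i}\quad\text{for }a\in P_\beta,
        \qquad
        B_{(\beta,i),b}=y_{(\beta,b),i}\quad\text{for }b\in Q_\beta,
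    \]
    and set all other entries to $0$. A pair $(a,b)\in R$ lies in exactly one rectangle $\beta$, so
    \[
        (AB)_{a,b}=\bigvee_{i\in[t]}\bigl(x_{(\beta,a),i}\wedge y_{(\beta,b),i}\bigr).
    \]
    The substitution therefore turns a circuit for $\COV_{R,\gamma}$ into a circuit for $\INT_{L,t}$ without increasing its size or depth.

    Let $h=\lceil 12/\theta\rceil$, and choose $\delta>0$ such that $\delta\leq\theta/8$ and $4h\delta<\theta-c$. Suppose that $\INT_{L,t}$ is $(S,d)$-computable with $S=n^{2+c}$ and $d\leq\delta\log n/\log\log n$. For large $n$ we have $\lambda\leq(3C_0\log n)^d\leq n^{2\delta}$, and hence $2\lambda/s\leq n^{-\theta/2}$. It follows that
    \[
        16S\abs{R}(2\lambda/s)^h\leq 16n^5n^{-6}\leq 1,
    \]
    so Theorem~\ref{thm:int} applies. Since $h$ and $\kappa$ are constants and $t/s^2=O(\log n)$, it gives $S\geq n^{2+\theta-4h\delta-o(1)}$. For large $n$, this contradicts $S=n^{2+c}$.
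\end{proof}

A circuit for the product yields a circuit for $\COV_{R,\gamma}$ by adding one gate with at most $n^2$ wires. To prove our lower bounds, it only remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:square}]
    Take $\gamma=1$ and
    \[
        q=2500,\qquad\kappa=300,\qquad\sigma=3/4,\qquad\nu=18.5.
    \]
    We have $1+2\ln q+2\sigma<18.15<\nu$, which gives~\eqref{eq:fit} and the first inequality in~\eqref{eq:params}. Also, $6\nu=111\leq\kappa$ and
    \[
        \kappa\Bigl(1-\sigma-\frac{\kappa+1}{q}\Bigr)=38.88\geq 38=2\nu+1.
    \]
    Finally, $\sigma/\nu=3/74>0.0405$. Proposition~\ref{prop:cover} thus applies with $c=0.0405$. For large $n$ we have $n^{2.04}+n^2\leq n^{2.0405}$, and halving $\delta$ makes room for the extra gate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}(i)]
    Take $\sigma=1/2$, $q=4(\kappa+1)$, and $\nu=(3+2\ln q)/\gamma$. Then~\eqref{eq:fit} holds, and~\eqref{eq:params} holds as soon as $\kappa\geq 8\nu+4$. Since $\nu$ grows only logarithmically with $\kappa$, there is such a $\kappa$ with $\kappa=O(\gamma^{-1}\log(2/\gamma))$. For this choice, $\sigma/\nu=\Omega(\gamma/\log(2/\gamma))$. Apply Proposition~\ref{prop:cover} with the exponent $\sigma/(2\nu)$. As before, the extra gate is absorbed by taking $c=\sigma/(3\nu)$ and halving $\delta$.
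\end{proof}

\section{Applications to Graph Properties and to Depth}
\label{sec:applications}
Since Proposition~\ref{prop:cover} concerns a single output, it also gives lower bounds for decision problems. The two properties below can be expressed in first-order logic with three variables, and they have circuits of depth three and cubic size. Graphs are given by their adjacency matrices.
\begin{corollary}
\label{cor:graphs}
    There is a constant $\delta>0$ such that, for all sufficiently large $N$, circuits of depth at most $\delta\log N/\log\log N$ need size at least $N^{2.04}$ to decide either of the following properties of an $N$-vertex graph.
    \begin{enumerate}[(i)]
        \item The graph has diameter at most two.
        \item Every edge of the graph lies in a triangle.
    \end{enumerate}
\end{corollary}
\begin{proof}
    Let $n=\lfloor(N-4)/3\rfloor$, and take $R$ from Proposition~\ref{prop:cover} with $\gamma=1$ and $c=0.0405$. We build a graph with a set $P$ of $n$ row vertices, a set $Q$ of $n$ column vertices, a set $Z$ of $N-4-2n\geq n$ middle vertices, and four further vertices $p_1,p_2,q_1,q_2$.
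    The sets $P$, $Z$, and $Q$ are independent. The edges between $P$ and $Z$ are given by $A$, and those between $Z$ and $Q$ by $B$, where both matrices are padded with zeros. The four further vertices form a clique. We join $p_1$ and $p_2$ to all of $P\cup Z$, and $q_1$ and $q_2$ to all of $Z\cup Q$. Whatever edges we add between $P$ and $Q$, vertices $a\in P$ and $b\in Q$ have a common neighbour if and only if $(AB)_{a,b}=1$.

    For (i), join $a\in P$ to $b\in Q$ exactly when $(a,b)\notin R$. Any two vertices outside $Q$ are at distance at most two through $p_1$, and any two vertices outside $P$ are at distance at most two through $q_1$. The diameter is therefore at most two if and only if $\COV_{R,1}(A,B)=1$.

    For (ii), join $a\in P$ to $b\in Q$ exactly when $(a,b)\in R$. Every other edge avoids $P$ or avoids $Q$, and so lies in a triangle with one of the four further vertices. Thus all edges lie in triangles if and only if $\COV_{R,1}(A,B)=1$.

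    In both cases each adjacency bit is a constant or an entry of $A$ or $B$. The result follows because $n^{2.0405}\geq N^{2.04}$ for large $N$.
\end{proof}
The graph in part (i) always has diameter at most three. The same bound therefore holds for approximating the diameter within any factor smaller than $3/2$.
\par
Lastly, we show that the restriction on the depth cannot be relaxed for rectangular products. We need the following consequence of Coppersmith's theorem, which holds for inner dimensions up to $b^{0.172}$.
\begin{theorem}[\cite{coppersmith}]
\label{thm:coppersmith}
    The product of a $b\times\lceil b^{1/6}\rceil$ matrix and a $\lceil b^{1/6}\rceil\times b$ matrix has a bilinear algorithm over $\mathbb{Q}$ with $b^{2+o(1)}$ multiplications.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rect}(ii)]
    Fix an integer $b\geq2$, with $k=\lceil b^{1/6}\rceil$, for which Theorem~\ref{thm:coppersmith} gives an algorithm with $r\leq b^{2+\varepsilon/2}$ multiplications. Necessarily $r\geq b^2\geq bk$. After clearing denominators, the algorithm has integer coefficients and computes $D$ times the product, for a positive integer $D$.

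    Apply it recursively to depth $\ell=\lceil\log_b n\rceil$, padding the inputs with zeros. This computes $D^\ell$ times the integer product of $A$ and $B$, in $O(\ell)$ layers of at most $r^\ell=O(n^{2+\varepsilon/2})$ operations each. One layer consists of multiplications. Every other operation is a linear combination of $O(1)$ values with fixed integer coefficients. The results lie between $0$ and $(Dk)^\ell$, so it suffices to compute modulo $2^j$ for some $j=O(\log n)$.

    Represent each value as the sum of two $j$-bit numbers. With carry-save addition, a linear combination takes $O(j)$ binary gates and depth $O(1)$. A multiplication, and the final test of whether an entry is nonzero, take $j^{O(1)}$ binary gates and depth $O(\log j)$. This gives a circuit for the Boolean product with fan-in two, size $n^{2+\varepsilon/2+o(1)}$, and depth $O(\log n)$.

    Cut this circuit into slices of depth $\lfloor\frac12\log\log n\rfloor$. Each gate is a function of at most $\sqrt{\log n}$ inputs or gates from earlier slices. Hence the gate and its negation both have disjunctive normal forms of size $n^{o(1)}$ in these values and their negations. Using these forms gives size $O(n^{2+\varepsilon})$ and depth $O(\log n/\log\log n)$.
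\end{proof}

Combining the two parts of Theorem~\ref{thm:rect} gives the exact order of the threshold.
\begin{corollary}
    For every $\gamma\in(0,1/6]$ and every sufficiently small $\varepsilon>0$, the least depth of a circuit of size at most $n^{2+\varepsilon}$ for the $\gamma$-rectangular product is $\Theta(\log n/\log\log n)$.
\end{corollary}

\section{Conclusion}
We proved that Boolean matrix multiplication and the diameter-two problem need $n^{2+\Omega(1)}$ wires in constant depth, with an exponent that does not depend on the depth. For thin rectangular products, this shows that the speed-up of fast matrix multiplication is unavailable below depth of order $\log n/\log\log n$.
\par
We have not proved a cubic bound, and the true exponent in constant depth remains open. We did not optimise the constant $2.04$. Any improvement to Lemma~\ref{lemma:decomposition} carries over: if sets of size $n^{2-o(1)}$ have $(K,n^{o(1)},s)$-decompositions with $s=n^{\theta}$ and $Ks^2\leq n^{1-\Omega(1)}$, then the proof of Proposition~\ref{prop:cover} gives every exponent below $2+\theta$. In view of~\cite{openai}, a value $\theta>1/4$ would extend the separation from fast matrix multiplication to square matrices. The approach cannot go beyond the exponent $5/2$.
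\par
Our proof counts wires, because it replaces each gate by a chain of binary gates. It would be interesting to obtain a superquadratic bound on the number of gates.
\par
Another problem that our argument leaves open is whether triangle detection needs superquadratic size in constant depth. We use the fact that every edge of $L$ has its own witnesses in a typical accepted input. This has no direct counterpart for a property that asks for only one triangle.

\end{document}
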